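\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}
\begin{document}

\title{On rapidly rotating toroidal solutions of the Einstein-Euler equations with ergoregions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Remark}{Remark}

\begin{abstract}
We prove that the Einstein-Euler equations have stationary, asymptotically flat, geodesically complete solutions on $\mathbb R^4$ which contain an ergoregion and no horizon. The matter is a thin, uniformly rotating ring. It may be homogeneous or polytropic with any adiabatic exponent $\gamma>1$, and its speed may be any $v\in(0,1)$. Its cross-section is obtained by distorting the planar Lane-Emden function. We compute the mass, the angular momentum and the surface redshift, which can be arbitrarily large, and we find that the threshold for an ergoregion is $v\exp(4v^2/(1-v^2))=1$. The construction also gives smooth solutions of the Einstein-Vlasov system with ergoregions.\\

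{\it Key Words and Phrases.} Einstein-Euler equations. Einstein-Vlasov system. Ergoregion. Relativistic Dyson rings. Lane-Emden function. Free boundary.\\

{\it 2020 Mathematics Subject Classification Numbers.} 35Q76, 35R35, 83C05, 83C55, 85A15.
\end{abstract}

\section{Introduction}

In general relativity a self-gravitating perfect fluid is described by
\begin{subequations}\label{EE}
\begin{align}
&\mathrm{Ric}_{\alpha\beta}-\tfrac12(\mathrm{tr}_g\mathrm{Ric})g_{\alpha\beta}=8\pi T_{\alpha\beta},\\
&T_{\alpha\beta}=(\rho+P)U_\alpha U_\beta+Pg_{\alpha\beta}.
\end{align}
\end{subequations}
The unknowns are a Lorentzian metric $g$ on $\mathbb R\times\mathbb R^3$, the energy density $\rho\ge0$ and the unit timelike velocity $U$. The speed of light and the gravitational constant are $1$. The fluid is barotropic, and we express $\rho$ and the pressure $P$ through the enthalpy $h=\int_0^P dP/(\rho+P)$:
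\begin{equation}\label{eos}
\rho=\rho(h),\qquad P=P(h)=\int_0^he^{h-h'}\rho(h')dh',\qquad \rho(h)=0\ \mbox{ for }h\le0 .
\end{equation}

The {\it ergoregion} of a stationary solution is the set where the Killing field that generates the time translations at infinity is spacelike. No observer can stay at rest there. The Kerr black hole has an ergoregion, and numerical computations have indicated for fifty years that a rotating body can have one without being a black hole. Our purpose is to prove that such bodies exist.\\

Let $(\varpi,z,\phi)$ be cylindrical coordinates, and write $x=(\varpi,z)\in\mathbb H:=\{\varpi>0\}$. We take
\begin{equation}\label{ansatz}
g=R^2G+e^{2\mu}(d\varpi^2+dz^2),\qquad G=G_{tt}dt^2+2G_{t\phi}dtd\phi+G_{\phi\phi}d\phi^2 ,
\end{equation}
where $G$ and $\mu$ depend on $x$ only and $R>0$ is a constant length. The fluid lies near $x_0:=(1,0)$ and rotates uniformly:
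\begin{equation}\label{velocity}
U=R^{-1}e^{-V}K,\qquad K=\partial_t+v\partial_\phi,\qquad e^{2V}=-G(K,K).
\end{equation}
We shall require $R^{-2}g$ to be Minkowskian at infinity. Thus $R$ is the radius of the ring, $\Omega=v/R$ is its angular velocity, and $v$ is its speed as judged from far away. Since $\nabla_\alpha T^{\alpha}{}_{\beta}=(\rho+P)\partial_\beta(h+V)$, the Euler equations become
\begin{equation}\label{bernoulli}
h+V=\mbox{const.}\quad\mbox{in the fluid.}
\end{equation}

The problem is the following.\\

{\bf (P) \ Given $v\in(0,1)$, find a solution of \eqref{EE}, \eqref{eos} on $\mathbb R\times\mathbb R^3$ of the form \eqref{ansatz}, \eqref{velocity}, with $\rho\not\equiv0$ bounded and compactly supported in space, such that in Cartesian coordinates $g$ is of class $W^{2,p}_{\rm loc}$ for all $p<\infty$, is smooth outside the support of $\rho$, and satisfies
$$\partial^i(R^{-2}g-g_{\rm Mink})=O(|x|^{-1-|i|})\quad\mbox{as }|x|\to\infty$$
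for every multi-index $i$. Decide whether it has an ergoregion.}\\

Newtonian fluid rings were studied by H.~Poincar\'e, S.~Kowalewsky, F.~W.~Dyson and L.~Lichtenstein; see \cite{AKM} for references. J.~Ostriker \cite{Ostriker} in 1964 expanded thin polytropic rings about the polytropic cylinder. Relativistic stars with ergoregions were computed by E.~M.~Butterworth and J.~R.~Ipser \cite{BI} in 1976. M.~Ansorg, A.~Kleinw\"achter and R.~Meinel \cite{AKM} computed homogeneous `relativistic Dyson rings' and observed ergoregions and unbounded redshifts. Other equations of state are treated numerically in \cite{FHA}, and a post-Newtonian expansion is given in \cite{HP}. For collisionless matter, tori with ergoregions were found numerically by E.~Ames, H.~Andr\'easson and A.~Logg \cite{AAL1,AAL2}.

The first existence theorem for rotating relativistic stars is due to U.~Heilig \cite{Heilig} in 1995. T.~Makino \cite{Makino1,Makino2} gave another construction. H.~Andr\'easson, M.~Kunze and G.~Rein \cite{AKR} treated the Einstein-Vlasov system, and M.~Thaller \cite{Thaller} included charge. All these solutions are close to spherical Newtonian ones. Around strongly relativistic static stars, M.~Mars, B.~Reina and R.~Vera \cite{MRV} solved the perturbation equations to second order. Ergoregions do occur in the exact dust disc of G.~Neugebauer and R.~Meinel \cite{NM}, whose source is a singular surface layer, and in the solutions of F.~E.~Jabiri \cite{Jabiri}, which contain a black hole. The existence of regular solutions far from spherical symmetry, and in particular of solutions with ergoregions, is listed as an open problem for the Einstein-Vlasov system in \cite[Section 3.1]{AA}. Section 3.2.3 of that survey suggests that thin rings may be tractable.

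We solve this problem, for fluids and for collisionless matter, by carrying over the method which J.~Jang and T.~Makino \cite{JM} devised for slowly rotating Newtonian stars.

\section{Main results}

\subsection{Planar Lane-Emden function}

The enthalpy $\lambda=h(x_0)$ will be small. In view of the application to the Vlasov equation we allow the equation of state to depend on $\lambda$, and we write $\rho_\lambda,P_\lambda$ for the functions in \eqref{eos}. Put
$$F_\lambda(u):=\rho_\lambda(\lambda u)/\rho_\lambda(\lambda).$$
Our assumption is\\

{\bf (AS):} $\rho_\lambda(h)$ is positive and continuous in $(\lambda,h)$ for $0<\lambda<\lambda_0$, $0<h\le2\lambda$. There is a positive nondecreasing $F\in C^1((0,2])$ such that $F_\lambda/F\to1$ uniformly on $(0,2]$ as $\lambda\to0$.\\

We set $F(u)=0$ for $u\le0$; a jump $F(0+)>0$ is allowed. A single equation of state, continuous for $h>0$, with
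$$\rho(h)=ch^n(1+o(1))\quad\mbox{as }h\to0+,\qquad c>0,\quad 0\le n<\infty,$$
satisfies {\bf (AS)} with $F(u)=u^n$. This covers the homogeneous fluid ($n=0$) and the law $P=\mathsf A\rho^\gamma$ for every $\gamma>1$ ($n=1/(\gamma-1)$).

The planar Lane-Emden function $\theta(\xi)$ solves
$$\theta''+\xi^{-1}\theta'+F(\theta)=0,\qquad\theta(0)=1,\quad\theta'(0)=0.$$
While $\theta>0$, the function $\xi\theta'$ is negative and decreasing. Hence $\theta$ has a first zero $\xi_1<\infty$. As in \cite{JM}, we continue $\theta$ by a negative harmonic function:
$$\theta(\xi)=-m_1\log(\xi/\xi_1)\ \mbox{ for }\xi>\xi_1,\qquad m_1:=\int_0^{\xi_1}F(\theta)\xi d\xi=-\xi_1\theta'(\xi_1).$$
Then $\theta\in C^{1,1}$, and $-\theta'(\xi)\ge\xi/C$ on $(0,2\xi_1]$.\\

We use the following notation.
\begin{itemize}
\item $\varepsilon>0$ is the small parameter, and $a:=e^{-1/\varepsilon}$ measures the thickness of the ring relative to its radius.
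\item $r:=|x-x_0|$ and $D_s:=\{r<s\}$. The operators $\nabla,\triangle$ are the flat ones in the plane.
\item $y=(x-x_0)/a=\xi e^{i\vartheta}$ ranges over $\mathfrak B:=\{|y|\le2\xi_1\}$, and $D_*:=x_0+a\mathfrak B$. We regard $\theta$ as a function of $y$.
\item $\tau_*:=2v^2/(1-v^2)$.
\item Constants $C$, and those implied by $O(\cdot)$, may depend on $v$ and on the family $\rho_\lambda$, but not on $\varepsilon$. This convention does not apply to limits $|x|\to\infty$.
\end{itemize}

\subsection{Main results}

Let $\mathfrak E_0$ be the space of continuous functions on $\mathfrak B$ which are even in $y_2$, with the supremum norm. Let $\mathfrak E:=\mathfrak E_0\cap C^{1/2}(\mathfrak B)$, with the H\"older norm.

\begin{Theorem}\label{Th1}
Assume {\bf (AS)} and let $0<v<1$. There is $\varepsilon_0>0$ such that for every $0<\varepsilon\le\varepsilon_0$ the problem {\bf (P)} has a solution with equation of state $\rho_\lambda$, for some $\lambda=(\tau_*/m_1+o(1))\varepsilon$. The solution is even in $z$, the matter lies in the interior of $D_*$, and
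$$h(x_0+ay)=\lambda u(y),\qquad u(0)=1,\qquad \|u-\theta\|_{\mathfrak E}\to0\ \mbox{ as }\varepsilon\to0.$$
If $\rho_\lambda$ is smooth on $(-\infty,2\lambda]$, then $g$ is smooth.
\end{Theorem}

The surface redshift $Z$ is defined, as in \cite{AKM}, by $1+Z=e^{-V}$ on the surface of the fluid. The function
$$\beta(v):=\frac{1-v^2}{4v^2}\log\frac1v$$
decreases from $\infty$ to $0$ on $(0,1)$. Let $v_*\approx0.421$ be the root of $\beta(v)=1$.

\begin{Theorem}\label{Th2}
For small $\varepsilon$ the solution in Theorem \ref{Th1} has the following properties.
\begin{enumerate}
\item[(1)] The fluid fills a solid torus $\{r<a\Xi(\vartheta)\}$, where $\Xi\in C^1$ and $\Xi\to\xi_1$ uniformly. On its surface the outer normal derivative of $h$ is finite and negative. Moreover $0\le P\le C\varepsilon\rho$, so the dominant and strong energy conditions hold.
\item[(2)] The slices $t={\rm const.}$ are spacelike Cauchy surfaces. All geodesics are complete, and there is no event horizon.
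\item[(3)] The redshift, the ADM mass and the angular momentum are
\begin{align*}
1+Z&=\frac1{\sqrt{1-v^2}}\exp\Big(\frac{2v^2}{1-v^2}\Big)+O(\varepsilon),\\
\frac MR&=\frac{2\pi v^2(1+v^2)}{(1-v^2)^2}\varepsilon+O(\varepsilon^2),\qquad
\frac J{R^2}=\frac{2\pi v^3}{(1-v^2)^2}\varepsilon+O(\varepsilon^2).
\end{align*}
\item[(4)] If $v<v_*$, then $\partial_t$ is timelike everywhere. If $v>v_*$, then in each slice the ergoregion $\{G_{tt}>0\}$ is a solid torus with smooth boundary, and it contains the closure of the fluid. On its boundary $a^{\beta(v)}/C\le r\le Ca^{\beta(v)}$, and outside its closure $\partial_t$ is timelike.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{Th3}
Let $0<v<1$. For every small $\varepsilon$ the Einstein-Vlasov system for particles of unit mass has a stationary axisymmetric solution $(g,f)$ of class $C^\infty$ on $\mathbb R\times\mathbb R^3$. The distribution function $f\ge0$ has compact support in position and momentum, and $g$ has all the properties in Theorems \ref{Th1} and \ref{Th2}. In particular it has an ergoregion when $v>v_*$.
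\end{Theorem}

As far as we know, these are the first existence proofs, for either system, of asymptotically flat stationary solutions with bounded density, an ergoregion and no horizon. The case $n=0$ gives thin relativistic Dyson rings. By (3), every positive number is a limit of their redshifts.

Three steps are taken from \cite{JM}. The free boundary is removed by extending the enthalpy negatively. The enthalpy is found from an integral equation $u=\mathcal G(u)+\cdots$ in which the central value of the potential is subtracted. The operator $1-D\mathcal G(\theta)$ is inverted by separating variables. The subtraction matters particularly here. The mass per unit length is $O(\varepsilon)$, but the potential is logarithmic and builds up to size $\varepsilon\log(1/a)=1$, so the metric is not close to the flat one. This large part is nearly constant across the fluid, and it drops out of the equation for $u$.

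Two further arguments are needed. To control the strong field we use corotating potentials near the ring, for which the square of the logarithmic gradient does not appear in the equations for $G$. To balance gravity against the centrifugal force we introduce an artificial uniform force, and then remove it by imposing the two-dimensional virial identity of Bonazzola and Gourgoulhon \cite{BG}. This identity has to be evaluated only to relative accuracy $O(\varepsilon)$, although the forces in question are exponentially small on the scale of the cross-section.

Sections \ref{S3} and \ref{S4} treat $D\mathcal G(\theta)$, and Section \ref{S5} treats the field equations. Theorems \ref{Th1}, \ref{Th2} and \ref{Th3} are proved in Sections \ref{S6}, \ref{S7} and \ref{S8}. Section \ref{S9} comments on what remains open.

\section{The Fr\'echet derivative of $\mathcal G$}\label{S3}

For a function or measure $\mathfrak g$ on $\mathfrak B$, and for $f\in\mathfrak E_0$, put
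\begin{align*}
\mathcal K\mathfrak g(y)&:=-\frac1{2\pi}\int_{\mathfrak B}\log|y-y'|\,\mathfrak g(dy'),\\
\Pi f&:=f-f(0)-b(f)y_1,\qquad b(f):=\frac1{\pi\xi_1}\int_0^{2\pi}f(\xi_1e^{i\vartheta})\cos\vartheta\,d\vartheta .
\end{align*}
Thus $\Pi1=0$, $(\Pi f)(0)=0$ and $b(\Pi f)=0$. We define
$$\mathcal G(u):=1+\Pi\mathcal KF(u).$$
The function $\theta-\mathcal KF(\theta)$ is radial and harmonic, hence constant. Therefore $\mathcal G(\theta)=\theta$.

Let $\theta_1:=|\theta'(\xi_1)|$, and consider the finite nonnegative measure
$$\mathsf M(d\xi):=F'(\theta(\xi))1_{\{\xi<\xi_1\}}d\xi+\theta_1^{-1}F(0+)\delta_{\xi_1}(d\xi).$$
It satisfies $\theta'\mathsf M=d(F\circ\theta)$. Define
\begin{align*}
D\mathcal G(\theta)w&:=\Pi\mathcal K\big(w\,\xi\mathsf M(d\xi)d\vartheta\big),\\
\mathcal N(w)&:=\mathcal G(\theta+w)-\theta-D\mathcal G(\theta)w .
\end{align*}
We control radial derivatives by the seminorm
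$$[w]:=\sup\{s^{-1}|w(e^{-s}y)-w(y)|:\ y\in\mathfrak B,\ s>0\}.$$

\begin{Proposition}\label{P1}
\begin{enumerate}
\item[(1)] For $w\in\mathfrak E_0$ we have $\|D\mathcal G(\theta)w\|_{C^{3/4}}+[D\mathcal G(\theta)w]\le C\|w\|_\infty$.
\item[(2)] As $t:=\|w\|_{\mathfrak E}\to0$ we have
$$\|\mathcal N(w)\|_{\mathfrak E}=o(t),\qquad[\mathcal N(w)]\le Ct,\qquad\|F(\theta+w)-F(\theta)\|_{L^1}\le Ct.$$
\end{enumerate}
\end{Proposition}

Both parts rest on one estimate.

\begin{Lemma}\label{L1}
If $|\mathfrak g|\le\xi\mathsf N(d\xi)d\vartheta$ for a measure $\mathsf N$ on $(0,2\xi_1]$ of total mass $\|\mathsf N\|$, then
$\|\mathcal K\mathfrak g\|_{C^{3/4}}+[\mathcal K\mathfrak g]\le C\|\mathsf N\|$. The same bound holds for $\Pi\mathcal K\mathfrak g$.
\end{Lemma}

\noindent{\it Proof.} For $p,q>0$ and $0<s<1$ we have
\begin{equation}\label{log}
|\log p-\log q|\le s^{-1}|p-q|^s(p^{-s}+q^{-s}),\qquad|y-\xi e^{i\vartheta}|\ge\xi|\sin(\vartheta-\arg y)| .
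\end{equation}
Since $|\sin|^{-s}$ is integrable, the choice $s=3/4$ bounds the H\"older seminorm. The inequality $|\log p|\le Cp^{-3/4}$ for $p\le4\xi_1$ bounds the supremum. Next,
$$y\cdot\nabla_y\log|y-\xi e^{i\vartheta}|=\frac12+\frac12\,\frac{|y|^2-\xi^2}{|y-\xi e^{i\vartheta}|^2}.$$
Up to sign the last fraction is the Poisson kernel. So for $|y|\ne\xi$ the absolute value of the left side has $\vartheta$-integral at most $2\pi$. Integration along rays bounds $[\mathcal K\mathfrak g]$. Finally, $\Pi f-f$ is an affine function with coefficients $O(\|f\|_\infty)$. $\square$\\

\noindent{\it Proof of Proposition \ref{P1}.} Part (1) is Lemma \ref{L1} with $\mathsf N=\|w\|_\infty\mathsf M$.

By monotonicity, $|F(\theta+w)-F(\theta)|\le F(\theta+t)-F(\theta-t)$. The $\xi$-integral of the right side is $O(t)$: on $[0,\xi_1/2]$ we use $F\in C^1$, and on $[\xi_1/2,2\xi_1]$ we take $\theta$ as the variable. With Lemma \ref{L1} this gives the last two bounds in (2).

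For the first bound write $F=F_c+F(0+)H$, where $H=1_{(0,\infty)}$ and $F_c$ is continuous. We treat the two parts separately. The remainder belonging to $F_c$ is dominated by
$$n_t(\xi):=\sup_{|s|\le t}|F_c(\theta+s)-F_c(\theta)-sF_c'(\theta)| .$$
Fix a small $c>0$. On $\{\theta\ge c\}$ we have $n_t=o(t)$ uniformly. On $\{\theta<c\}$ we have $n_t\le F_c(\theta+t)-F_c(\theta-t)+tF_c'(\theta)$, whose integral over that set is at most $CtF_c(c+t)$. Letting $t\to0$ and then $c\to0$, we get $\int n_td\xi=o(t)$, and Lemma \ref{L1} applies.

The remainder belonging to $H$ is $\mathfrak g=\mathfrak g_\vartheta(d\xi)d\vartheta$, where
$$\mathfrak g_\vartheta=(H(\theta+w)-H(\theta))\xi d\xi-\theta_1^{-1}\xi_1w(\xi_1e^{i\vartheta})\delta_{\xi_1}.$$
This measure is supported in $|\xi-\xi_1|\le Ct$ and has total variation $O(t)$. On that interval
$$\theta+w=-\theta_1(\xi-\xi_1)+w(\xi_1e^{i\vartheta})+O(t^{3/2}),$$
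so $\int\mathfrak g_\vartheta(d\xi)=O(t^{3/2})$. By \eqref{log} with $s=1/2$, replacing $\log|y-\xi e^{i\vartheta}|$ by $\log|y-\xi_1e^{i\vartheta}|$ changes $\mathcal K\mathfrak g$ by $O(t^{3/2})$. Hence $\|\mathcal K\mathfrak g\|_\infty=O(t^{3/2})$. Lemma \ref{L1} gives $\|\mathcal K\mathfrak g\|_{C^{3/4}}=O(t)$, and interpolation gives $\|\mathcal K\mathfrak g\|_{\mathfrak E}=O(t^{7/6})$. $\square$

\section{Eigenvalue problem for $D\mathcal G(\theta)$}\label{S4}

By Proposition \ref{P1} (1), $D\mathcal G(\theta)$ is compact on $\mathfrak E_0$ and on $\mathfrak E$. To invert $1-D\mathcal G(\theta)$ it therefore suffices to prove

\begin{Lemma}\label{L2}
If $w\in\mathfrak E_0$ and $D\mathcal G(\theta)w=w$, then $w=0$.
\end{Lemma}

The proof compares the higher modes with the translation mode $\theta'$. This is a known device in the three-dimensional problem; see \cite{SW,JM2}.\\

\noindent{\it Proof.} Let $w_j(\xi):=\pi^{-1}\int_0^{2\pi}w\cos j\vartheta\,d\vartheta$, and let $\xi_<,\xi_>$ be the smaller and the larger of $\xi,\xi'$. The projection $\Pi$ does not affect the modes $j\ge2$. For these the Fourier expansion of the logarithm gives
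\begin{equation}\label{mode}
w_j(\xi)=\frac1{2j}\int\Big(\frac{\xi_<}{\xi_>}\Big)^jw_j(\xi')\xi'\mathsf M(d\xi').
\end{equation}
On the other hand, $\theta'\mathsf M=d(F\circ\theta)$ and an integration by parts give
\begin{equation}\label{transl}
\frac12\int\frac{\xi_<}{\xi_>}|\theta'(\xi')|\xi'\mathsf M(d\xi')=\frac1\xi\int_0^\xi F(\theta(\xi'))\xi'd\xi'=|\theta'(\xi)| .
\end{equation}
By \eqref{mode} we have $|w_j|\le C\xi$, so $c_j:=\sup|w_j|/|\theta'|$ is finite. Now \eqref{mode} and \eqref{transl} yield $c_j\le c_j/j$. Hence $w_j=0$ for $j\ge2$.

In $\{|y|<\xi_1\}$ the function $w$ is $C^1$ and satisfies $\triangle w+F'(\theta)w=0$. Also $w(0)=b(w)=0$, because $w$ is in the range of $\Pi$. From $(\xi w_0')'=-\xi F'(\theta)w_0$ and $w_0(0)=0$ we get $w_0=0$ on $[0,\xi_1]$. The functions $w_1$ and $\theta'$ both solve
$$(\xi f')'-\xi^{-1}f+\xi F'(\theta)f=0\quad\mbox{on }(0,\xi_1).$$
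The constant $\xi(w_1'\theta'-w_1\theta'')$ tends to $0$ as $\xi\to0$, so $w_1$ is a multiple of $\theta'$. Since $w_1(\xi_1)=\xi_1b(w)=0$, the multiple is zero.

Thus $w=0$ for $|y|\le\xi_1$. As $\mathsf M$ is supported in $[0,\xi_1]$, we conclude that $w=D\mathcal G(\theta)w=0$. $\square$\\

The Fredholm alternative now gives

\begin{Proposition}\label{P2}
The operator $1-D\mathcal G(\theta)$ has a bounded inverse on $\mathfrak E_0$ and on $\mathfrak E$.
\end{Proposition}

\section{The gravitational field of a thin ring}\label{S5}

\subsection{Reduced field equations}

Put
$$W:=\sqrt{-\det G},\qquad\mathsf J_i:=G^{-1}\partial_iG,\qquad\hat\rho:=4\pi e^{2\mu}\rho,\qquad\hat P:=4\pi e^{2\mu}P.$$
Let $A,B$ range over $t,\phi$ and $i,j$ over $\varpi,z$, and let $\mathsf D$ be the connection of $e^{2\mu}\delta_{ij}$. The Ricci tensor of \eqref{ansatz} is given by the standard formulas
\begin{gather*}
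\mathrm{Ric}^A{}_B=-\frac{e^{-2\mu}}{2W}\partial_i(W\mathsf J_i)^A{}_B,\qquad\mathrm{Ric}_{Ai}=0,\\
\mathrm{Ric}_{ij}=-(\triangle\mu)\delta_{ij}-\mathsf D_i\mathsf D_j\log W-\tfrac14\mathrm{tr}(\mathsf J_i\mathsf J_j).
\end{gather*}
The equations \eqref{EE} say that
$$\mathsf Z:=\mathrm{Ric}-8\pi\big((\rho+P)U\otimes U+\tfrac12(\rho-P)g\big)$$
vanishes. The components $\mathsf Z_{AB}=0$ read
\begin{equation}\label{E1}
\mathcal E(G):=W^{-1}G\,\partial_i(W\mathsf J_i)=-4(\hat\rho+\hat P)e^{-2V}GK\otimes GK-2(\hat\rho-\hat P)G .
\end{equation}
Their trace is $\triangle W=4\hat PW$. Given this, and using $\mathrm{tr}\,\mathsf J^2=(\mathrm{tr}\,\mathsf J)^2-2\det\mathsf J$, the equation $\delta^{ij}\mathsf Z_{ij}=0$ becomes
\begin{equation}\label{E2}
\triangle\mu=q(G)-\hat\rho-\hat P,\qquad q(G):=\tfrac14(\det\mathsf J_\varpi+\det\mathsf J_z).
\end{equation}
With $\partial:=\frac12(\partial_\varpi-i\partial_z)$, the two remaining equations are $Q=0$, where
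\begin{equation}\label{E3}
Q:=\partial^2W-2\partial\mu\,\partial W-\tfrac12W\det(G^{-1}\partial G)=-\tfrac14W(\mathsf Z_{\varpi\varpi}-\mathsf Z_{zz}-2i\mathsf Z_{\varpi z}).
\end{equation}
We shall solve \eqref{E1} and \eqref{E2}, and recover $Q=0$ from the next lemma. The constant $\alpha$ in it is the artificial force.

\begin{Lemma}\label{L3}
Let $G,\mu\in W^{2,4}_{\rm loc}(\mathbb H)$ solve \eqref{E1}, \eqref{E2}, with $G$ Lorentzian and $K$ timelike on $D_*$. Suppose that $\rho,P$ vanish outside $D_*$ and are given on $D_*$ by \eqref{eos}, where $h<0$ near $\partial D_*$ and $h+V={\rm const.}+\alpha\varpi$. Then
$$\bar\partial Q=\tfrac12\alpha W(\hat\rho+\hat P)$$
in the sense of distributions on $\mathbb H$.
\end{Lemma}

\noindent{\it Proof.} The tensor $\mathsf Z$ has only $ij$ components and is trace-free. It therefore equals the Einstein tensor minus $8\pi T$, and its divergence is $e^{-2\mu}W^{-1}\partial_i(W\mathsf Z_{ij})$. The contracted Bianchi identity holds in distributions for our metrics, by mollification. Hence
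$$\partial_i(W\mathsf Z_{ij})=-2W(\hat\rho+\hat P)\partial_j(h+V).$$
Since $Q=-\frac12W(\mathsf Z_{\varpi\varpi}-i\mathsf Z_{\varpi z})$, we have $\bar\partial Q=-\frac14\big(\partial_i(W\mathsf Z_{i\varpi})-i\partial_i(W\mathsf Z_{iz})\big)$. The claim follows. $\square$

\subsection{Inner and outer potentials}

Suppose that $G=\Gamma(x,Y)$, where $Y\in\mathbb R^3$ and the derivative $\Gamma_Y$ is an isomorphism onto the symmetric matrices. Then $\Gamma_Y^{-1}\mathcal E(G)$ is $\triangle Y$ plus a function of $(x,Y,\nabla Y)$. We combine two classical parametrizations of this kind.

The outer one is $\Gamma^{\rm out}(x,X)$, with $X=(\nu,\omega,B-1)$ and
$$G=-e^{2\nu}dt^2+W^2e^{-2\nu}(d\phi-\omega dt)^2,\qquad W=\varpi B.$$
Let $\triangle_N:=\triangle+(N-2)\varpi^{-1}\partial_\varpi$. This is the Laplacian of $\mathbb R^N$ acting on functions of $z$ and of the distance $\varpi$ to the $z$-axis, a point of view also used in \cite{AKR}. Put $(N_1,N_2,N_3):=(3,5,4)$ and $(\mathcal LX)^j:=\triangle_{N_j}X^j$. Then
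\begin{equation}\label{split}
\Gamma_X^{-1}\mathcal E(G)=\mathcal LX+\mathcal R(X),\qquad q(G)=\varpi^{-1}\partial_\varpi X^1+\mathcal R^0(X),
\end{equation}
where $\mathcal R=(\mathcal R^1,\mathcal R^2,\mathcal R^3)$ and
\begin{equation}\label{outer}
\begin{aligned}
\mathcal R^1&=\nabla\log B\cdot\nabla\nu-\tfrac12W^2e^{-4\nu}|\nabla\omega|^2,\\
\mathcal R^2&=\nabla(3\log B-4\nu)\cdot\nabla\omega,\qquad\mathcal R^3=0,\\
\mathcal R^0&=\nabla\log B\cdot\nabla\nu-|\nabla\nu|^2+\tfrac14W^2e^{-4\nu}|\nabla\omega|^2 .
\end{aligned}
\end{equation}

The inner one uses the corotating angle $\phi'=\phi-vt$:
\begin{equation}\label{innerG}
G=-e^{2V}(dt+Ad\phi')^2+W^2e^{-2V}d\phi'^2 .
\end{equation}
Here $V$ is the function in \eqref{velocity}. In the coordinates $(t,\phi')$ we have $\mathsf J^{\phi'}{}_t=-e^{4V}W^{-2}\nabla A$, $\mathsf J^t{}_t=2\nabla V-A\mathsf J^{\phi'}{}_t$ and $\mathrm{tr}\,\mathsf J=2\nabla\log W$. So \eqref{E1} becomes
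\begin{equation}\label{inner}
\begin{aligned}
\triangle V+\nabla\log W\cdot\nabla V+\tfrac12e^{4V}W^{-2}|\nabla A|^2&=\hat\rho+3\hat P,\\
\triangle A+\nabla(4V-\log W)\cdot\nabla A&=0,\\
\triangle W&=4\hat PW,
\end{aligned}
\end{equation}
and
\begin{equation}\label{innerq}
q(G)=\nabla\log W\cdot\nabla V-|\nabla V|^2+\tfrac14e^{4V}W^{-2}|\nabla A|^2 .
\end{equation}
What we need from \eqref{inner} is that $|\nabla V|^2$ does not occur and that $A$ has no source. For $v\varpi<1$ the Minkowski metric corresponds to
$$e^{2V_0}=1-v^2\varpi^2,\qquad A_0=-v\varpi^2/(1-v^2\varpi^2),\qquad W_0=\varpi .$$
We write \eqref{innerG} as $\Gamma^{\rm in}(x,Y)$ with $Y=(V-V_0,A-A_0,W-W_0)$.

Fix $0<\delta<1/4$ with $v(1+3\delta)<1$, and a smooth function $\chi(r)$ which equals $1$ on $D_\delta$ and is supported in $D_{2\delta}$. On $D_{3\delta}$ define the smooth invertible matrix
$$\mathsf T(x):=\Gamma^{\rm in}_Y(x,0)^{-1}\Gamma^{\rm out}_X(x,0).$$
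From now on we use the single parametrization
$$G=\Gamma(x,X):=\chi\,\Gamma^{\rm in}(x,Y)+(1-\chi)\Gamma^{\rm out}(x,X),\qquad Y:=\mathsf TX,$$
and we define $\mathcal R,\mathcal R^0$ by \eqref{split} with this $\Gamma$. On the annulus $D_{2\delta}\setminus D_\delta$ this requires $X$ to be small, which it will be.

The maps $\Gamma$ and $\Gamma^{\rm out}$ agree to first order at $X=0$ for every $x$, and $\mathcal E$ and $q$ vanish at the Minkowski metric. Hence $\mathcal R$ and $\mathcal R^0$ are smooth functions of $(x,X,\nabla X)$ which vanish to second order at $(X,\nabla X)=0$. Outside $D_{2\delta}$ they are given by \eqref{outer}. On $D_\delta$, the quantities $\mathsf T\mathcal R$ and $\mathcal R^0$ are the left side of \eqref{inner} and the right side of \eqref{innerq}, minus their linearizations at $Y=0$. For matter in $D_\delta$, the equation \eqref{E1} is
\begin{equation}\label{Xeq}
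\mathcal LX=\mathsf T^{-1}(\hat\rho+3\hat P,\,0,\,4\hat PW)-\mathcal R(X).
\end{equation}

We need one column of $\mathsf T^{-1}$. The two sets of potentials are related by
$$G_{\phi\phi}=W^2e^{-2\nu}=W^2e^{-2V}-e^{2V}A^2,\qquad G(K,\partial_\phi)=G_{\phi\phi}(v-\omega)=-e^{2V}A.$$
Differentiating with respect to $V$ at the Minkowski values, we find
\begin{equation}\label{column}
\mathsf T(x_0)^{-1}(1,0,0)=\Big(1+\tau_*,\,-\frac{4v}{1-v^2},\,0\Big).
\end{equation}

\subsection{Weighted estimates}

Let $\langle x\rangle:=1+|x|$ and
$$d:=\min\{1,\max\{a,r\}\},\qquad\ell:=1+\log(1/d),\qquad\mathfrak m:=d^{-3/2}+\varepsilon d^{-2}+a^{-2}1_{D_*}.$$
Since $\varepsilon\log(1/a)=1$, we have
\begin{equation}\label{weight}
\varepsilon\ell\le2,\qquad\ell\le d^{-1},\qquad\mathfrak m\le Cd^{-2},\qquad\int_{D_{2\delta}}\mathfrak m\,dx\le C.
\end{equation}
We write $\triangle_N^{-1}$ for convolution with the fundamental solution in $\mathbb R^N$. For $N=2$ the kernel is $\frac1{2\pi}\log|x|$, and functions are extended evenly in $\varpi$.

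\begin{Lemma}\label{L4}
\begin{enumerate}
\item[(1)] Let $2\le N\le5$ and $|f|\le\mathfrak m\langle x\rangle^{-N-1}$. Then $|\nabla\triangle_N^{-1}f|\le Cd^{-1}\langle x\rangle^{1-N}$. If $N\ge3$, then also $|\triangle_N^{-1}f|\le C\ell\langle x\rangle^{2-N}$.
\item[(2)] Let $\psi\in W^{2,4}(D_{2\delta})$ satisfy $|\triangle\psi|\le c_1d^{-3/2}+c_2\mathfrak m$, and let $|\psi|+|\nabla\psi|\le c_1$ on $\partial D_{2\delta}$. Then $|\nabla\psi|\le C(c_1d^{-1/2}+c_2d^{-1})$ on $D_\delta$.
\end{enumerate}
\end{Lemma}

\noindent{\it Proof.} For $x\in D_{2\delta}$ and $d=d(x)$ we claim that
\begin{equation}\label{conv}
\int_{D_{2\delta}}\frac{\mathfrak m(x')}{|x-x'|}dx'\le\frac Cd,\qquad\int_{D_{2\delta}}\frac{d(x')^{-3/2}}{|x-x'|}dx'\le\frac C{d^{1/2}}.
\end{equation}
Where $|x-x'|\le d/2$ we have $d(x')\ge d/2$, and both bounds follow. The rest of the first integral is at most $(2/d)\int\mathfrak m$. In the second integral, the region $d/2\le|x-x'|\le2d$ lies in $D_{3d}$, and for $|x-x'|\ge2d$ we have $d(x')\ge|x-x'|/2$. Each of these regions contributes $O(d^{-1/2})$. This proves \eqref{conv}, and (2) follows from Green's representation formula.

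In (1), the part of $f$ outside $D_\delta$ is $O(\langle x\rangle^{-N-1})$, and the bounds for it are standard. The part inside $D_\delta$ has bounded $L^1$ norm, which gives the bounds for $x\notin D_{2\delta}$. For $x\in D_{2\delta}$ and $x'\in D_\delta$ we have
$$\int_{S^{N-2}}\big(|x-x'|^2+\varpi\varpi'|e-e'|^2\big)^{(1-N)/2}de'\le\frac C{|x-x'|}.$$
So \eqref{conv} bounds the gradient. Radial integration from $\partial D_{2\delta}$ bounds the function. $\square$\\

For $\Lambda>0$ let $\mathfrak X_\Lambda$ be the set of $X\in C^1(\overline{\mathbb H};\mathbb R^3)$, even in $z$, such that
\begin{align}
|X^j|&\le\Lambda\varepsilon\ell\langle x\rangle^{2-N_j},&|\nabla X^j|&\le\Lambda\varepsilon d^{-1}\langle x\rangle^{1-N_j}&&\mbox{on }\mathbb H,\label{Xa}\\
|\nabla Y^2|&\le\Lambda\varepsilon d^{-1/2},&|\nabla Y^3|&\le\Lambda\varepsilon(d^{-1/2}+\varepsilon d^{-1})&&\mbox{on }D_\delta.\label{Xb}
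\end{align}
Superscripts on $X,Y,\mathcal R$, and on $f$ below, denote components. Integrating from $\partial D_\delta$, we get
\begin{equation}\label{Ysize}
|Y^1|\le C\Lambda,\qquad|Y^2|+|Y^3|\le C\Lambda\varepsilon\qquad\mbox{on }D_\delta.
\end{equation}
Outside $D_\delta$ we have $|X|\le C\Lambda\varepsilon$. So for $\varepsilon$ small, depending on $\Lambda$, the matrix $\Gamma(x,X)$ is Lorentzian and $\Gamma_X$ is invertible on all of $\mathbb H$.

\begin{Proposition}\label{P3}
If $X\in\mathfrak X_\Lambda$ and $\varepsilon$ is small, depending on $\Lambda$, then
\begin{align*}
|\mathcal R^j(X)|&\le C_\Lambda\varepsilon^2\mathfrak m\langle x\rangle^{-N_j-1},\qquad j=1,2,3,\\
\big|\mathcal R^0(X)+1_{D_\delta}|\nabla Y^1|^2\big|&\le C_\Lambda\varepsilon^2\mathfrak m\langle x\rangle^{-4},\\
|(\mathsf T\mathcal R(X))^j|&\le C_\Lambda\varepsilon^2d^{-3/2}\quad\mbox{on }D_{2\delta},\qquad j=2,3.
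\end{align*}
\end{Proposition}

\noindent{\it Proof.} Outside $D_{2\delta}$ we insert \eqref{Xa} in \eqref{outer}. On the annulus all terms are $O(|X|^2+|\nabla X|^2)\le C_\Lambda\varepsilon^2$.

On $D_\delta$ the lower order terms of \eqref{inner} and \eqref{innerq} are polynomials of degree two in $\nabla Y$. Their coefficients are smooth in $(x,Y)$ on the compact range \eqref{Ysize}. After subtraction of the linearization, the terms of degree zero and one leave at most
$$C_\Lambda(|Y|^2+|Y||\nabla Y|)\le C_\Lambda\varepsilon^2\ell d^{-1}\le C_\Lambda\varepsilon^2d^{-3/2}.$$
The equation for $W$ has no such terms at all. In the equation for $A$, the terms of degree two are bounded by $C_\Lambda|\nabla Y||\nabla Y^2|\le C_\Lambda\varepsilon^2d^{-3/2}$. In the equation for $V$ they are bounded by
$$C_\Lambda(|\nabla Y^1||\nabla Y^3|+|\nabla Y^2|^2)\le C_\Lambda\varepsilon^2(d^{-3/2}+\varepsilon d^{-2}).$$
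In \eqref{innerq} they consist of $-|\nabla Y^1|^2$ and terms with this last bound. $\square$

\section{Existence of rings: Proof of Theorem \ref{Th1}}\label{S6}

\subsection{The fixed point}

We choose $\Lambda$ large, then $\eta>0$ small, then $\varepsilon$ small. Let $\mathfrak S$ be the set of $(X,w,k,\tau)\in\mathfrak X_\Lambda\times\mathfrak E\times\mathfrak E_0\times\mathbb R$ with
$$\|w\|_{\mathfrak E}\le\eta,\qquad[w]\le\eta^{1/2},\qquad\|k\|_\infty\le\varepsilon^{1/2},\qquad\tau_*/2\le\tau\le2\tau_* .$$
The function $k(y)$ stands for $\mu(x_0+ay)-\mu(x_0)$. The set $\mathfrak S$ is nonempty, closed and convex in the Fr\'echet space $C^1_{\rm loc}(\overline{\mathbb H})\times\mathfrak E_0\times\mathfrak E_0\times\mathbb R$. Below, $o(1)$ refers to $\varepsilon\to0$ and is uniform on $\mathfrak S$.

Given a point of $\mathfrak S$, put $\lambda:=\varepsilon\tau/m_1$ and $u:=\theta+w$. Outside the thin annulus $\{|\theta|\le\eta\}$ the function $u$ has the sign of $\theta$. In the annulus $\xi\theta'\le-m_1/2$, while $[w]\le m_1/4$ for small $\eta$. Hence
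\begin{equation}\label{mono}
u+\tfrac14m_1\log\xi\ \mbox{ is nonincreasing along rays in }\{|\theta|\le\eta\}.
\end{equation}
In particular $u$ has exactly one zero on each ray, and $u<0$ near $\partial\mathfrak B$. Define on $D_*$
\begin{equation}\label{source}
\hat\rho:=\frac\lambda{a^2}e^{2k}F_\lambda(u),\qquad\hat P:=\frac\lambda{a^2}e^{2k}\frac{P_\lambda(\lambda u)}{\rho_\lambda(\lambda)},
\end{equation}
and extend both functions by zero. By \eqref{eos} and {\bf (AS)},
\begin{equation}\label{sourcebd}
0\le\hat\rho\le C\varepsilon a^{-2}1_{D_*},\qquad0\le\hat P\le C\varepsilon\hat\rho .
\end{equation}
By Proposition \ref{P1} (2),
\begin{equation}\label{kappa}
\kappa:=\frac1{2\pi}\int\hat\rho\,dx=\varepsilon\tau\big(1+O(\|w\|_{\mathfrak E})+o(1)\big).
\end{equation}
We define a map $\mathfrak T(X,w,k,\tau)=(\tilde X,\tilde w,\tilde k,\tilde\tau)$ in four steps.\\

{\it Step 1: the potentials.} Let $f=(f^1,f^2,f^3)$ be the right side of \eqref{Xeq}, and put $\tilde X^j:=\triangle_{N_j}^{-1}f^j$ and $\tilde Y:=\mathsf T\tilde X$. In this paragraph $C$ is independent of $\Lambda$, and $\varepsilon$ is so small that $C_\Lambda\varepsilon\le1$ and $W\le2$ on $D_*$. By \eqref{sourcebd} and Proposition \ref{P3},
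$$|f^j|\le C\varepsilon\mathfrak m\langle x\rangle^{-N_j-1}.$$
By Lemma \ref{L4} (1), $\tilde X$ satisfies \eqref{Xa} with $C$ in place of $\Lambda$. On $D_{2\delta}$ it follows that
\begin{equation}\label{Ytilde}
|\triangle\tilde Y-\mathsf Tf|\le C(|\tilde X|+|\nabla\tilde X|)\le C\varepsilon d^{-1}.
\end{equation}
The last bound of Proposition \ref{P3} then gives
$$|\triangle\tilde Y^2|\le C\varepsilon d^{-3/2},\qquad|\triangle\tilde Y^3|\le C\varepsilon d^{-3/2}+C\varepsilon^2\mathfrak m .$$
By Lemma \ref{L4} (2), $\tilde Y$ satisfies \eqref{Xb} with $C$ in place of $\Lambda$. We fix $\Lambda$ larger than these constants. Then $\tilde X\in\mathfrak X_\Lambda$.

From now on constants may depend on $\Lambda$. Let
$$\Psi(x):=\frac1{2\pi}\int\log|x-x'|\hat\rho(x')dx' .$$
By \eqref{sourcebd},
\begin{equation}\label{Psi}
|\nabla\Psi|\le C\varepsilon d^{-1},\qquad\nabla\Psi=\kappa\nabla\log r+O(\varepsilon ar^{-2})\ \mbox{ for }r\ge4\xi_1a .
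\end{equation}
By \eqref{Ytilde} and Proposition \ref{P3}, $|\triangle(\tilde Y^1-\Psi)|\le C(\varepsilon d^{-3/2}+\varepsilon^2\mathfrak m)$. So Lemma \ref{L4} (2) gives
\begin{equation}\label{YPsi}
|\nabla(\tilde Y^1-\Psi)|\le C(\varepsilon d^{-1/2}+\varepsilon^2d^{-1})\quad\mbox{on }D_\delta .
\end{equation}
Since $\log(1/a)=1/\varepsilon$, we deduce from \eqref{Psi} and \eqref{YPsi} that
\begin{equation}\label{energy}
\int_{D_\delta}|\nabla\tilde Y^1|^2dx=2\pi\kappa^2/\varepsilon+O(\varepsilon^2).
\end{equation}

{\it Step 2: the enthalpy.} Put $\tilde V:=V_0+\tilde Y^1$ and
$$\mathfrak e:=1-\lambda^{-1}\Pi\big(\tilde V(x_0+a\,\cdot)\big)-\mathcal G(u),\qquad\tilde w:=(1-D\mathcal G(\theta))^{-1}(\mathcal N(w)+\mathfrak e).$$
We have $\Psi(x_0+ay)=\kappa\log a-\lambda\mathcal K(e^{2k}F_\lambda(u))(y)$, and $\Pi$ annihilates the constant $\kappa\log a$. Thus
$$\mathfrak e=\Pi\mathcal K\big(e^{2k}F_\lambda(u)-F(u)\big)-\lambda^{-1}\Pi\big((V_0+\tilde Y^1-\Psi)(x_0+a\,\cdot)\big).$$
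Now $\|\Pi\psi\|_{C^1}\le C\|\nabla\psi\|_\infty$, and $\mathcal K$ is bounded from $L^\infty$ to $C^1$. By {\bf (AS)} and \eqref{YPsi},
$$\|\mathfrak e\|_{C^1}\le C\big(\|e^{2k}F_\lambda(u)-F(u)\|_\infty+a/\varepsilon+a^{1/2}+\varepsilon\big)=o(1).$$
For small $\eta$, Propositions \ref{P1} and \ref{P2} give
\begin{equation}\label{wbd}
\|\tilde w\|_{\mathfrak E}\le\tfrac12\|w\|_{\mathfrak E}+o(1)\le\eta .
\end{equation}
From $\tilde w=D\mathcal G(\theta)\tilde w+\mathcal N(w)+\mathfrak e$ we also get $[\tilde w]\le C\eta+o(1)\le\eta^{1/2}$. Note that the definition of $\tilde w$ can be rewritten as
\begin{equation}\label{wform}
(1-D\mathcal G(\theta))(\tilde w-w)=1-\lambda^{-1}\Pi\big(\tilde V(x_0+a\,\cdot)\big)-u .
\end{equation}

{\it Step 3: the conformal factor.} Put
\begin{gather*}
f^0:=\mathcal R^0(\tilde X)+f^1-\hat\rho-\hat P,\qquad\sigma:=\triangle_2^{-1}f^0,\\
\tilde k(y):=(\sigma-\tilde X^1)(x_0+ay)-(\sigma-\tilde X^1)(x_0).
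\end{gather*}
Since $|\nabla\tilde Y^1|^2\le C\varepsilon^2d^{-2}\le C\varepsilon\mathfrak m$, we have $|f^0|\le C\varepsilon\mathfrak m\langle x\rangle^{-4}$. Lemma \ref{L4} (1) gives $|\nabla\sigma|\le C\varepsilon/d$. Hence $\|\tilde k\|_{C^1}\le C\varepsilon\le\varepsilon^{1/2}$.\\

{\it Step 4: the virial.} By \eqref{column}, \eqref{sourcebd} and Proposition \ref{P3},
$$\int_{\mathbb H}f^1dx=2\pi\kappa(1+\tau_*)+O(\varepsilon^2).$$
With \eqref{energy} and the bound for $\mathcal R^0$ this gives
\begin{equation}\label{virial}
I:=\int_{\mathbb H}f^0dx=2\pi\kappa(\tau_*-\kappa/\varepsilon)+O(\varepsilon^2).
\end{equation}
Put $\tilde\tau:=\tau+I/(2\pi\kappa)$. By \eqref{kappa} and \eqref{virial}, $\tilde\tau=\tau_*+O(\eta)+o(1)$, which lies in $[\tau_*/2,2\tau_*]$.\\

We have shown that $\mathfrak T$ maps $\mathfrak S$ into itself; every step preserves evenness in $z$. Now fix $\varepsilon$, so that $\mathfrak m$ is a bounded function. As the argument ranges over $\mathfrak S$, the functions $\tilde X$, $\tilde w$, $\tilde k$ stay bounded in $C^{1,1/2}_{\rm loc}$, $C^{1/2}$, $C^1$ respectively. Hence $\mathfrak T(\mathfrak S)$ is relatively compact.

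To prove continuity, take a convergent sequence in $\mathfrak S$. By \eqref{mono} the zero set of the limit $u$ has measure zero. So $\hat\rho$, $\hat P$ and $f$ converge almost everywhere, under the fixed majorants above. By dominated convergence $\kappa$ converges, and $\tilde X$ converges in $C^1_{\rm loc}$. The same argument then applies to $f^0$, $\sigma$ and $I$. Finally $\tilde w$ converges in $\mathfrak E_0$, by \eqref{wform} and Proposition \ref{P2}.

The Schauder-Tychonoff theorem gives a fixed point $(X,w,k,\tau)$. At this point $I=0$. From \eqref{virial}, \eqref{wbd} and \eqref{kappa} we obtain
\begin{equation}\label{final}
\kappa=\tau_*\varepsilon+O(\varepsilon^2),\qquad\|w\|_{\mathfrak E}=o(1),\qquad\tau=\tau_*+o(1).
\end{equation}

Set $G:=\Gamma(x,X)$, $h(x_0+ay):=\lambda u(y)$ and $\mu:=\sigma-X^1+\log R$, where $R$ is defined by
$$4\pi e^{2\mu(x_0)}\rho_\lambda(\lambda)=\lambda/a^2 .$$
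Since $k=\tilde k$, the functions \eqref{source} are $4\pi e^{2\mu}\rho_\lambda(h)$ and $4\pi e^{2\mu}P_\lambda(h)$. We have $G,\mu\in W^{2,p}_{\rm loc}(\mathbb H)$ for all $p<\infty$. The equation \eqref{E1} holds because $\mathcal LX=f$. The equation \eqref{E2} holds because
$$\triangle\mu=f^0-f^1+\varpi^{-1}\partial_\varpi X^1=q(G)-\hat\rho-\hat P .$$
By \eqref{wform} we have $u(0)=1$, and there is a real constant $\alpha$ with
\begin{equation}\label{alpha}
h+V=\lambda+V(x_0)+\alpha(\varpi-1)\quad\mbox{on }D_* .
\end{equation}

\subsection{Removal of the artificial force}

\begin{Proposition}\label{P4}
We have $\alpha=0$ and $Q=0$. On the axis $\varpi=0$ we have $e^\sigma=B$.
\end{Proposition}

\noindent{\it Proof.} Outside $D_*$ the matter terms vanish, so $X$ and $\sigma$ are smooth in $\mathbb H\setminus D_*$ by elliptic regularity. Outside $D_{2\delta}$ we have $X=(\nu,\omega,B-1)$, $\mathcal LX=-\mathcal R$ and $\triangle\sigma=\mathcal R^0-\mathcal R^1$. By \eqref{outer}, the right sides are smooth functions of $\varpi^2$, $X$ and the products $\nabla X^i\cdot\nabla X^j$. Recall that a function which is even in $\varpi$ is of class $C^{l,1/2}$ exactly when the function it defines on $\mathbb R^N$ is. So Schauder estimates in $\mathbb R^{N_j}$ and in $\mathbb R^2$ show, by induction on $l$, that $X$ and $\sigma$ are smooth and even across the axis.

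The even extension of $f^0$ has integral $2I=0$. Its first moments vanish by symmetry, and it is $O(|x|^{-4})$. Expanding the logarithmic kernel, we find $\sigma=O(|x|^{-3/2})$. The same Schauder estimates on rescaled annuli then give
\begin{equation}\label{decay}
\partial^iX^j=O(|x|^{2-N_j-|i|}),\qquad\partial^i\sigma=O(|x|^{-3/2-|i|})
\end{equation}
for every multi-index $i$.

Outside $D_{2\delta}$ the formula \eqref{E3} becomes
$$Q=\partial^2W-2\partial\sigma\,\partial W+2W(\partial\nu)^2-\tfrac12W^3e^{-4\nu}(\partial\omega)^2,\qquad W=\varpi B.$$
By \eqref{decay}, $Q=O(|x|^{-5/2})$. Since $B$ and $\sigma$ are even in $\varpi$,
\begin{equation}\label{axis}
Q=\tfrac i2B\,\partial_z(\sigma-\log B)\quad\mbox{on }\varpi=0 .
\end{equation}
In particular $\mathrm{Re}\,Q=0$ on the axis. By \eqref{alpha} and Lemma \ref{L3},
$$\partial_\varpi\mathrm{Re}\,Q-\partial_z\mathrm{Im}\,Q=\alpha W(\hat\rho+\hat P).$$
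Integrate this over a large half disc. The axis contributes nothing, and the contribution of the semicircle tends to zero. Hence $\alpha\int W(\hat\rho+\hat P)dx=0$, and so $\alpha=0$.

Lemma \ref{L3} now says that $Q$ is holomorphic in $\mathbb H$. Its real part vanishes on the axis and at infinity, hence everywhere by the maximum principle. So $Q$ is constant, and the constant is $0$. By \eqref{axis}, $\sigma-\log B$ is constant on the axis, and by \eqref{decay} it is zero there. $\square$\\

Thus \eqref{EE} and \eqref{bernoulli} hold for $\varpi>0$. Outside $D_{2\delta}$ we can write
\begin{align}
R^{-2}g=-e^{2\nu}dt^2+e^{-2\nu}\Big(&B^2\big(d\varpi^2+\varpi^2(d\phi-\omega dt)^2\big)\nonumber\\
&+e^{2\sigma}dz^2+\frac{e^{2\sigma}-B^2}{\varpi^2}(\varpi d\varpi)^2\Big).\label{cart}
\end{align}
By Proposition \ref{P4} the last quotient is smooth and even in $\varpi$. So $g$ is smooth across the axis in Cartesian coordinates, and the vacuum equations hold there by continuity. By \eqref{decay} and Taylor's formula in $\varpi$, the quotient is $O(|x|^{-7/2})$, and each derivative gains a factor $|x|^{-1}$. This gives the decay required in {\bf (P)}.

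If $\rho_\lambda$ is smooth, then $h={\rm const.}-V$ turns \eqref{inner} and \eqref{E2} into a semilinear elliptic system on $D_*$ with smooth nonlinearities. Hence $g$ is smooth. Together with \eqref{final}, this proves Theorem \ref{Th1}. $\square$

\section{Properties of the rings: Proof of Theorem \ref{Th2}}\label{S7}

Integrate \eqref{Psi} and \eqref{YPsi} from $\partial D_\delta$. Using \eqref{final} and \eqref{Ysize}, we obtain on $D_\delta$
\begin{equation}\label{profile}
V=V_0-\tau_*\varepsilon\log(1/d)+O(\varepsilon),\qquad A=A_0+O(\varepsilon),\qquad W=\varpi+O(\varepsilon).
\end{equation}
The quantity $\varepsilon\log(1/d)$ increases from $O(\varepsilon)$ on $\partial D_\delta$ to $1+O(\varepsilon)$ on $D_*$.

\subsection{Surface of the fluid}

By \eqref{alpha}, $u$ is $C^1$. By \eqref{mono} it has one zero $\Xi(\vartheta)$ on each ray, and $\xi\partial_\xi u\le-m_1/4$ there. Hence $\Xi$ is $C^1$, and the outer normal derivative of $h$ is finite and negative. The convergence $\Xi\to\xi_1$ follows from $\|w\|_\infty\to0$. The bound on $P$ is \eqref{sourcebd}. This proves (1).

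\subsection{Causal structure}

The expression $G_{\phi\phi}=W^2e^{-2V}-e^{2V}A^2$ is decreasing in $V$. So \eqref{profile} gives $G_{\phi\phi}\ge\varpi^2-C\varepsilon>0$ on $D_\delta$. Outside $D_\delta$ we have $G_{\phi\phi}=\varpi^2(1+O(\varepsilon))$. Thus the slices are spacelike, and on all of $\mathbb H$
$$G=-\mathsf n^2dt^2+G_{\phi\phi}(d\phi-\bar\omega dt)^2,\qquad\mathsf n^2:=W^2/G_{\phi\phi},\quad\bar\omega:=-G_{t\phi}/G_{\phi\phi}.$$
Outside $D_{2\delta}$ we have $\mathsf n=e^\nu$ and $\bar\omega=\omega$. By continuity and \eqref{decay}, the functions $\mathsf n,1/\mathsf n,\bar\omega,\varpi\bar\omega$ are bounded, and the metric of the slices is uniformly equivalent to the Euclidean one. Causal curves therefore have bounded coordinate speed, and the slices are Cauchy surfaces.

Along a geodesic $c$ the quantities $E=-g(\dot c,\partial_t)$, $L=g(\dot c,\partial_\phi)$ and $g(\dot c,\dot c)$ are constant. Hence $\dot t=(E-\bar\omega L)/(R\mathsf n)^2$ is bounded, and then so is the spatial velocity. Thus $c$ extends to all values of its parameter.

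For a small constant $s>0$ the field $\partial_t+\bar\omega\partial_\phi+s\partial_z$ is timelike everywhere. Its integral curves join each point to the asymptotic region, both to the future and to the past. So there is no horizon. This proves (2).

\subsection{Redshift, mass and angular momentum}

On $D_*$, \eqref{profile} gives $V=\frac12\log(1-v^2)-\tau_*+O(\varepsilon)$. This is the formula for $Z$.

By \eqref{cart} and \eqref{decay}, the metric of the slices is $R^2(e^{-2\nu}\delta_{ij}+O(|x|^{-3/2}))$. Hence $4\pi M/R$ is the flux of $\nabla\nu$ at infinity in $\mathbb R^3$. The angular momentum is determined by $|x|^3\omega\to2J/R^2$. The fundamental solution in $\mathbb R^5$ is $-1/(8\pi^2|x|^3)$, and $|S^3|=2\pi^2$. Therefore
$$\frac MR=\frac12\int_{\mathbb H}f^1\varpi\,dx,\qquad\frac J{R^2}=-\frac18\int_{\mathbb H}f^2\varpi^3dx .$$
By \eqref{column}, \eqref{sourcebd} and Proposition \ref{P3}, these equal $\pi\kappa(1+\tau_*)+O(\varepsilon^2)$ and $\pi\kappa v/(1-v^2)+O(\varepsilon^2)$. Inserting \eqref{final} proves (3).

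\subsection{Ergoregion}

Outside $D_\delta$ we have $G_{tt}=-1+O(\varepsilon)$ by \eqref{Xa}. On $D_\delta$, \eqref{innerG} gives
$$G_{tt}=-e^{2V}(1-vA)^2+v^2W^2e^{-2V}.$$
Here $1-vA=e^{-2V_0}+O(\varepsilon)>0$. So $G_{tt}$ has the sign of
$$S:=\log\frac{vW}{1-vA}-2V=\log(v\varpi)+2\tau_*\varepsilon\log(1/d)+O(\varepsilon).$$
For $\varepsilon\le r\le\delta$ we have $S\le\log(v(1+\delta))+o(1)<0$. For $r\le\varepsilon$, the identity $\log v=-2\tau_*\beta$, with $\beta=\beta(v)$, gives
\begin{equation}\label{S}
S=2\tau_*\varepsilon\big(\log(a^\beta/d)+O(1)\big).
\end{equation}

If $v<v_*$, then $\beta>1$ and $a^\beta/d\le a^{\beta-1}\to0$. Hence $S<0$ throughout.

If $v>v_*$, then $0<\beta<1$. By \eqref{S} there is $C$ such that $S>0$ for $r\le a^\beta/C$ and $S<0$ for $r\ge Ca^\beta$. The first of these regions contains $D_*$. Between them $S$ is smooth, and \eqref{Psi}, \eqref{YPsi} and \eqref{Xb} give
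$$r\partial_rS=-2\kappa+O(\varepsilon a/r+r^{1/2}+\varepsilon^2)=-2\tau_*\varepsilon+O(\varepsilon^2)<0 .$$
So $\{S=0\}$ is a smooth closed curve which meets each ray from $x_0$ once, and $\{S>0\}$ is its interior. This proves (4), and Theorem \ref{Th2} is established. $\square$

\section{Collisionless matter: Proof of Theorem \ref{Th3}}\label{S8}

In the Einstein-Vlasov system the matter is a function $f\ge0$ on the bundle of future unit timelike vectors $p$. It is constant along the geodesic flow, and in an orthonormal frame $T_{\alpha\beta}=\int p_\alpha p_\beta f\,d^3p/p^0$. We use the familiar fact that an isotropic $f$ behaves as a perfect fluid.

Fix $\Phi\in C^\infty(\mathbb R)$ with $\Phi=0$ on $(-\infty,0]$ and $\Phi>0$ on $(0,\infty)$. Let $p^0=-g(U,p)$ and
\begin{equation}\label{f}
f=\Phi\big((h-\log p^0)/\lambda\big).
\end{equation}
The substitution $p^0=e^s$ shows that $T$ is the tensor of a perfect fluid with
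\begin{align*}
\rho_\lambda(h)&=4\pi\int_0^\infty\Phi\Big(\frac{h-s}\lambda\Big)e^{3s}(e^{2s}-1)^{1/2}ds,\\
P_\lambda(h)&=\frac{4\pi}3\int_0^\infty\Phi\Big(\frac{h-s}\lambda\Big)e^{s}(e^{2s}-1)^{3/2}ds .
\end{align*}
These functions are smooth and vanish for $h\le0$. An integration by parts gives $P_\lambda'=\rho_\lambda+P_\lambda$, which is \eqref{eos}. Uniformly for $0<u\le2$,
$$\rho_\lambda(\lambda u)=4\pi\sqrt2\,\lambda^{3/2}(1+O(\lambda))\int_0^u\Phi(s)(u-s)^{1/2}ds .$$
The last integral is positive, increasing and smooth for $u>0$. So {\bf (AS)} holds, and Theorems \ref{Th1} and \ref{Th2} give a smooth metric $g$.

Define $f$ by \eqref{f} over $D_*$ and by $0$ elsewhere. Since $h<0$ near $\partial D_*$ and $p^0\ge1$, the function $f$ is smooth, with compact support in position and momentum. Over $D_*$ we have
$$h-\log p^0=(h+V)-\log\big(-g(K,p)/R\big).$$
The first term is constant by \eqref{bernoulli}. The second is constant along geodesics, because $K$ is a Killing field. Hence $f$ solves the Vlasov equation, and Theorem \ref{Th3} follows. $\square$

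\begin{Remark}
J.~L.~Friedman \cite{Friedman} predicted that scalar waves grow on spacetimes with an ergoregion and no horizon. G.~Moschidis \cite{Moschidis} proved the following. Consider a smooth, globally hyperbolic, stationary, asymptotically flat spacetime without horizon. Suppose that its ergoregion is nonempty and smoothly bounded, that the stationary Killing field is timelike outside the closure of the ergoregion, and that this field spans a timelike plane with a commuting axial Killing field along the boundary. Then some solution of $\Box_g\psi=0$ with smooth compactly supported data has unbounded energy. By Theorem \ref{Th2}, the solutions of Theorem \ref{Th3} with $v>v_*$ satisfy these hypotheses. So this instability occurs on backgrounds which solve the Einstein equations with ordinary matter.
\end{Remark}

\section{Discussion}\label{S9}

For small $v$, Theorem \ref{Th2} (3) reduces to $v^2\approx(M/2\pi R)\log(1/a)$. This is the leading term of the classical relation for thin Newtonian rings. For fixed $v$ we have $M/R\to0$ and $J/M^2\to\infty$ as $\varepsilon\to0$. An ergoregion therefore needs no lower bound on $M/R$ or on $P/\rho$.

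Our $\varepsilon_0$ depends on $v$, and we have not treated the joint limit $v\to1$, $\varepsilon\to0$. In particular we do not reach the transition to the extreme Kerr black hole observed in \cite{AKM}, nor the string-like limit with a finite deficit angle observed in \cite{AAL2}. Since we use Schauder's theorem, we do not claim uniqueness or continuous dependence on $(v,\varepsilon)$. Whether a fluid body with the topology of a ball can be proved to carry an ergoregion is also left open.

\begin{thebibliography}{99}

\bibitem{AA} E. Ames and H. Andr\'easson, Stationary solutions of the axially symmetric Einstein-Vlasov system: present status and open problems, arXiv:2310.00776.

\bibitem{AAL1} E. Ames, H. Andr\'easson and A. Logg, On axisymmetric and stationary solutions of the self-gravitating Vlasov system, arXiv:1603.05404.

\bibitem{AAL2} E. Ames, H. Andr\'easson and A. Logg, Cosmic string and black hole limits of toroidal Vlasov bodies in general relativity, arXiv:1803.11224.

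\bibitem{AKR} H. Andr\'easson, M. Kunze and G. Rein, Rotating, stationary, axially symmetric spacetimes with collisionless matter, Comm. Math. Phys. 329 (2014), 787--808.

\bibitem{AKM} M. Ansorg, A. Kleinw\"achter and R. Meinel, Relativistic Dyson rings and their black hole limit, Astrophys. J. 582 (2003), L87; arXiv:gr-qc/0211040.

\bibitem{BG} S. Bonazzola and E. Gourgoulhon, A virial identity applied to relativistic stellar models, Class. Quantum Grav. 11 (1994), 1775.

\bibitem{BI} E. M. Butterworth and J. R. Ipser, On the structure and stability of rapidly rotating fluid bodies in general relativity. I, Astrophys. J. 204 (1976), 200.

\bibitem{FHA} T. Fischer, S. Horatschek and M. Ansorg, Uniformly rotating rings in general relativity, Mon. Not. R. Astron. Soc. 364 (2005), 943--947.

\bibitem{Friedman} J. L. Friedman, Ergosphere instability, Comm. Math. Phys. 63 (1978), 243--255.

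\bibitem{Heilig} U. Heilig, On the existence of rotating stars in general relativity, Comm. Math. Phys. 166 (1995), 457--493.

\bibitem{HP} S. Horatschek and D. Petroff, Uniformly rotating homogeneous rings in post-Newtonian gravity, arXiv:1005.0294.

\bibitem{Jabiri} F. E. Jabiri, Stationary axisymmetric Einstein-Vlasov bifurcations of the Kerr spacetime, arXiv:2202.10245.

\bibitem{JM} J. Jang and T. Makino, On slowly rotating axisymmetric solutions of the Euler-Poisson equations, Arch. Ration. Mech. Anal. 225 (2017), 873--900.

\bibitem{JM2} J. Jang and T. Makino, On rotating axisymmetric solutions of the Euler-Poisson equations, arXiv:1712.05241.

\bibitem{Makino1} T. Makino, On slowly rotating axisymmetric solutions of the Einstein-Euler equations, arXiv:1705.07392.

\bibitem{Makino2} T. Makino, On the axisymmetric metric generated by a rotating perfect fluid with the vacuum boundary, arXiv:2008.13179.

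\bibitem{MRV} M. Mars, B. Reina and R. Vera, Existence and uniqueness of compact rotating configurations in GR in second order perturbation theory, arXiv:2007.12552.

\bibitem{Moschidis} G. Moschidis, A proof of Friedman's ergosphere instability for scalar waves, Comm. Math. Phys. 358 (2018), 437--520; arXiv:1608.02035.

\bibitem{NM} G. Neugebauer and R. Meinel, General relativistic gravitational field of a rigidly rotating disk of dust: solution in terms of ultraelliptic functions, Phys. Rev. Lett. 75 (1995), 3046.

\bibitem{Ostriker} J. Ostriker, The equilibrium of self-gravitating rings, Astrophys. J. 140 (1964), 1067.

\bibitem{SW} W. A. Strauss and Y. Wu, Steady states of rotating stars and galaxies, arXiv:1703.04067.

\bibitem{Thaller} M. Thaller, Rotating clouds of charged Vlasov matter in general relativity, arXiv:1907.10517.

\end{thebibliography}

\end{document}
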